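\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}

\title{Equilateral Triangles and Simplices in Sets of Half Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
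We study how large the Hausdorff dimension of a set $E\subset\R^d$ must be to force a similar copy of a prescribed simplex. For the equilateral triangle, M\'ath\'e showed that the threshold is at least $d/2$, while the theorems of Iosevich--Liu and Iosevich--Magyar place it somewhere below $d$. We determine it asymptotically: every Borel set with
$\dimH(E)>d/2+Cd^{1/4}\sqrt{\log d}$
contains the vertices of an equilateral triangle. The same holds for regular $m$-simplices, with an extra factor $m^2$ in the error term. No Fourier decay or regularity of $E$ is assumed.

For an arbitrary nondegenerate simplex $V$, we prove that dimension greater than $(1-c_V)d$ suffices when $d$ is large. No other finite configurations have this property, and $c_V$ must depend on the shape. The main tool is an estimate, uniform in $d$, for high derivatives of the edge-length density in the level parameter. It shows that a set which misses a simplex has exponentially few approximate copies of it.
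\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{Prescribed triangles in sets of large dimension}

Let $V=\{v_0,\ldots,v_m\}$, $m\geq2$, be a finite subset of a Euclidean space. A set $E\subset\R^d$ \textit{contains a similar copy} of $V$ if there are $x_0,\ldots,x_m\in E$ and $\ell>0$ such that $|x_i-x_j|=\ell|v_i-v_j|$ for all $i,j$. The dimensional threshold for $V$ is
\begin{equation*}
s_d(V)=\sup\big\{\dimH(E):E\subset\R^d\text{ is compact and contains no similar copy of }V\big\}.
\end{equation*}
We call $V$ a \textit{nondegenerate $m$-simplex} if it is affinely independent. We write $\Delta_m$ for the vertex set of a regular $m$-simplex, so that $\Delta_2$ is an equilateral triangle.

In the plane, dimension does not force any triangle. Constructions of Falconer \cite{Falconer} and Maga \cite{Maga} give $s_2(V)=2$ for every three-point set $V$, and Keleti \cite{Keleti} proved the corresponding statement on the line. Harangi, Keleti, Kiss, Maga, M\'ath\'e, Mattila and Strenner \cite[Section~1]{HKKMMMS} asked whether this persists in higher dimensions and, if it does not, what dimension guarantees a similar copy of three given points. M\'ath\'e \cite[Remark~6.3]{Mathe} singled out the equilateral triangle and proved that
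\begin{equation}\label{eq:mathe}
s_d(\Delta_2)\geq\frac d2.
\end{equation}

In the positive direction, Iosevich and Liu \cite{IosevichLiu} found equilateral triangles in sets of dimension sufficiently close to $d$ when $d\geq4$. Iosevich and Magyar \cite{IosevichMagyar} proved that $s_{m+1}(V)<m+1$ for every nondegenerate $m$-simplex. By slicing, this gives $s_d(V)\leq d-\eps_V$ for all $d\geq m+1$, with a small $\eps_V>0$. Chan, {\L}aba and Pramanik \cite{ChanLabaPramanik} obtained prescribed configurations under an additional Fourier decay hypothesis. We know of no earlier bound of the form $s_d(V)\leq(1-c)d$, with $c>0$ independent of $d$, for any triangle.

More is known when the shape is not prescribed. Palsson and Romero Acosta \cite{PalssonRomeroAcosta} showed that the congruence classes of triangles in $E$ form a set with nonempty interior when $d\geq4$ and $\dimH(E)>2d/3+1$. Related results on interior and on positive measure appear in \cite{GIT24,BFOPR}, and for two points a proof of the Falconer distance conjecture at the threshold $d/2$ has recently been announced \cite{OpenAI}; see also \cite{ILLLR}. These theorems produce many configurations, but they do not say whether a given one occurs.

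\subsection{Regular simplices}

Our main theorem shows that \eqref{eq:mathe} is sharp up to a term of lower order.

\begin{theorem}[Regular simplices]\label{thm:regular}
There is an absolute constant $C$ with the following property. Let $2\leq m\leq d^{1/5}$, and let $E\subset\R^d$ be a Borel set. If
\begin{equation}\label{eq:main-threshold}
\dimH(E)>\frac d2+Cm^2d^{1/4}\sqrt{\log d},
\end{equation}
then $E$ contains the vertices of a regular $m$-simplex. Moreover, the set of side lengths of such simplices has nonempty interior.
\end{theorem}

\begin{corollary}[The threshold for equilateral triangles and regular simplices]\label{cor:threshold}
For every fixed $m\geq2$,
\begin{equation*}
\frac d2\leq s_d(\Delta_m)\leq\frac d2+O_m\big(d^{1/4}\sqrt{\log d}\big).
\end{equation*}
In particular, $s_d(\Delta_m)/d\to1/2$ as $d\to\infty$.
\end{corollary}

This answers the question of \cite{HKKMMMS} asymptotically for the equilateral triangle, and shows that the leading term does not depend on the number of vertices. We do not determine $s_d(\Delta_m)$ exactly, and the hypothesis \eqref{eq:main-threshold} is vacuous in low dimensions.

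The theorem also has a pinned form.

\begin{corollary}[Exceptional pins]\label{cor:pins}
Let $2\leq m\leq d^{1/5}$, and let $E\subset\R^d$ be compact. The points of $E$ that belong to no similar copy of $\Delta_m$ in $E$ form a set of Hausdorff dimension at most $d/2+Cm^2d^{1/4}\sqrt{\log d}$.
\end{corollary}

\subsection{Simplices of arbitrary shape}

Throughout the paper,
\begin{equation*}
N=\binom{m+1}{2}
\end{equation*}
denotes the number of edges. Near the regular simplex we have a bound with explicit constants.

\begin{theorem}[Nearly regular simplices]\label{thm:nearly-regular}
Let $\eps\geq0$, and suppose that $\big||v_i-v_j|^2-1\big|\leq\eps$ for all $i\neq j$. If $E\subset\R^d$ is a Borel set and
\begin{equation*}
\dimH(E)>\frac d2+11N\big(\eps d+2\sqrt{Nd}\big),
\end{equation*}
then $E$ contains a similar copy of $V$.
\end{theorem}

For example, $\dimH(E)>d/2+115\sqrt d$ guarantees an equilateral triangle. For a general simplex we save a fixed proportion of the ambient dimension.

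\begin{theorem}[All nondegenerate simplices]\label{thm:general}
For every nondegenerate simplex $V$ there are $c_V>0$ and $d_V$ such that, for $d\geq d_V$, every Borel set $E\subset\R^d$ with
\begin{equation*}
\dimH(E)>(1-c_V)d
\end{equation*}
contains a similar copy of $V$.
\end{theorem}

Theorem~\ref{thm:general} is a counterpart, for Hausdorff dimension, of the exponential density theorem of Frankl and R\"odl \cite{FranklRodl}. It cannot be extended to other configurations, and it cannot be made uniform in the shape.

\begin{proposition}[Limits of the theorem]\label{prop:limits}
Let $d\geq2$.
\begin{enumerate}
\item If $V$ is affinely dependent, then $s_d(V)=d$.
\item If $0<\eta\leq1/3$ and $V=\{v_0,v_1,v_2\}$ satisfies $|v_0-2v_1+v_2|<\eta|v_0-v_2|$, then
\begin{equation*}
s_d(V)\geq\Big(1-\frac{C}{\sqrt{\log(1/\eta)}}\Big)d
\end{equation*}
for an absolute constant $C$.
\end{enumerate}
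\end{proposition}

Thus $\limsup_{d\to\infty}s_d(V)/d<1$ exactly when $V$ is a nondegenerate simplex, and the constant $1/2$ of Corollary~\ref{cor:threshold} fails for sufficiently flat triangles. The first part of the proposition is an immediate consequence of a theorem of M\'ath\'e \cite{Mathe}. The second uses powers of a Cantor set with Behrend digits, of the kind considered by Fraser, Shmerkin and Yavicoli \cite{FraserShmerkinYavicoli}.

\subsection{Differentiation in the level parameter}

Our starting point is the work of Palsson and Psaromiligkos \cite{PalssonPsaromiligkos} on pinned volumes. They reduce a problem about simplices to an estimate in which only two vertices move. They also convert surplus dimension into regularity of a configuration density, using the fact that each derivative in the level parameter costs one power of the frequency \cite[Lemma~2.2 and Proposition~3.1]{PalssonPsaromiligkos}. The first derivative is enough to produce an interval of values, but it does not locate the interval.

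We use a number of derivatives that grows with $d$. If a compact set misses a given simplex, then the density of its edge-length vectors vanishes near one point. Taylor's theorem makes the density exponentially small on a box around that point, and the side of this box is proportional to the number of available derivatives. To reach a contradiction, it is enough to find an exponentially small proportion of \textit{approximate} copies, with a better exponent. For regular simplices these come from Ramsey's theorem, which was used to find almost equilateral triangles in \cite[Section~4]{HKKMMMS}. For general simplices they come from concentration of measure, which was used to find approximate angles in \cite[Section~7]{Mathe}.

The usual Frostman estimates lose a factor exponential in $d$, which is too much for Theorem~\ref{thm:regular}. We avoid the loss by rescaling at a point and a scale where a Gaussian density ratio is largest. Iosevich and Magyar \cite[Lemma~1]{IosevichMagyar} normalized the Frostman constant by a similar choice of a ball, and the Gaussian ratio is the one that defines the entropy of Colding and Minicozzi \cite{ColdingMinicozzi}. With this normalization, the two-point oscillatory estimate holds with constant exactly one.

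\subsection{Organization}

Section~\ref{sec:preliminaries} introduces the Gaussian normalization and proves the two-point estimate. Section~\ref{sec:gap} passes from approximate to exact copies and derives Theorem~\ref{thm:nearly-regular}. Section~\ref{sec:regular} contains the Ramsey argument and the proofs of Theorem~\ref{thm:regular} and its corollaries. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general} and Proposition~\ref{prop:limits} in Section~\ref{sec:examples}. Section~\ref{sec:future} lists some remaining problems.

\section{Preliminaries on normalized measures}\label{sec:preliminaries}

Balls are closed, $|A|$ is the Lebesgue measure of a set $A$, and $\gamma$ is the standard Gaussian measure on $\R^d$. If $\mu(A)>0$, we write $\mu_A=\mu|_A/\mu(A)$.

\subsection{Choice of location and scale}

Let $0<s\leq d$. We call a compactly supported probability measure $\mu$ on $\R^d$ \textit{$s$-normalized} if
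\begin{equation}\label{eq:normalized}
\int e^{a\cdot x-b|x|^2/2}\,d\mu(x)
\leq
(1+b)^{-s/2}\exp\Big(\frac{|a|^2}{2(1+b)}\Big)
\end{equation}
for all $a\in\R^d$ and $b>-1$. For integer $s$, the standard Gaussian measure on an $s$-dimensional subspace gives equality whenever $a$ lies in that subspace.

\begin{lemma}[Gaussian normalization]\label{lem:normalization}
Let $E\subset\R^d$ be a Borel set, and let $0<s<\dimH(E)$. Then some image of $E$ under a translation and a dilation contains the support of an $s$-normalized measure.
\end{lemma}

\begin{proof}
Fix $s<s'<\dimH(E)$. By Frostman's lemma \cite[Theorem~8.8]{MattilaBook}, there is a probability measure $\mu_0$ with compact support in $E$ such that $\mu_0(B(z,r))\leq C_0r^{s'}$ for all $z$ and $r$. For $z\in\R^d$ and $\tau>0$, set
\begin{equation*}
F(z,\tau)=\tau^{-s/2}\int e^{-|x-z|^2/(2\tau)}\,d\mu_0(x).
\end{equation*}
This function is continuous and positive. We have $F(z,\tau)\leq\tau^{-s/2}$ and
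\begin{equation*}
F(z,\tau)
=
\tau^{-s/2}\int_0^\infty\mu_0\big(B(z,\sqrt{2\tau u})\big)e^{-u}\,du
\leq
C_1\tau^{(s'-s)/2},
\end{equation*}
with $C_1$ independent of $z$ and $\tau$. Also, $F(z,\tau)\to0$ as $|z|\to\infty$, uniformly for $\tau$ in compact subsets of $(0,\infty)$. Hence $F$ attains its maximum at some point $(z_0,\tau_0)$.

Push $\mu_0$ forward under $x\mapsto(x-z_0)/\sqrt{\tau_0}$ and multiply it by a constant. We may then assume that
\begin{equation*}
F(z,\tau)\leq F(0,1)=1
\end{equation*}
for all $z$ and $\tau$. The measure $d\mu=e^{-|x|^2/2}\,d\mu_0$ is a probability measure. Completing the square shows that the left side of \eqref{eq:normalized} equals the right side multiplied by
\begin{equation*}
F\Big(\frac{a}{1+b},\frac1{1+b}\Big)\leq1.
\qedhere
\end{equation*}
\end{proof}

All of our conclusions are invariant under translations and dilations. When applying the lemma, we therefore assume that $\supp\mu\subset E$.

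\subsection{Moment estimates}

\begin{lemma}[Norms and distances]\label{lem:moments}
If $\mu$ is $s$-normalized, then $\int|x|^2\,d\mu=s$, and
\begin{equation*}
\int\Big(\frac{|x|^2-s}{2}\Big)^2d\mu(x)\leq\frac s2,
\qquad
\iint\Big(\frac{|x-y|^2}{2}-s\Big)^2d\mu(x)\,d\mu(y)\leq2s.
\end{equation*}
\end{lemma}

\begin{proof}
The smooth function
\begin{equation*}
H(a,b)=\log\int e^{a\cdot x-b|x|^2/2}\,d\mu(x)+\frac s2\log(1+b)-\frac{|a|^2}{2(1+b)}
\end{equation*}
is nonpositive and vanishes at the origin. Its gradient vanishes there, which gives $\int x\,d\mu=0$ and $\int|x|^2\,d\mu=s$. The inequality $\partial_b^2H(0,0)\leq0$ is the first estimate. The inequality $D_a^2H(0,0)\leq0$ says that $\Sigma=\int xx^T\,d\mu$ satisfies $\Sigma\leq I$. Therefore
\begin{equation*}
\iint(x\cdot y)^2\,d\mu(x)\,d\mu(y)=\tr\Sigma^2\leq\tr\Sigma=s.
\end{equation*}
Finally,
\begin{equation}\label{eq:distance-decomposition}
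\frac{|x-y|^2}{2}-s=\frac{|x|^2-s}{2}+\frac{|y|^2-s}{2}-x\cdot y.
\end{equation}
The three terms on the right are orthogonal in $L^2(\mu\times\mu)$, and the second estimate follows.
\end{proof}

The Ramsey argument passes to very small subsets. The next lemma shows that typical inner products remain of size $O(\sqrt d)$ on such subsets.

\begin{lemma}[Inner products on small subsets]\label{lem:hereditary}
Let $\mu$ be $s$-normalized, and let $A$ be a Borel set with $\mu(A)\geq e^{-\sqrt d}$. Then
\begin{equation*}
(\mu_A\times\mu_A)\big(\{(x,y):|x\cdot y|\leq13\sqrt d\}\big)\geq\frac12.
\end{equation*}
\end{lemma}

\begin{proof}
Let $S=\int xx^T\,d\mu_A(x)$. Let $P$ be the orthogonal projection onto the span of the eigenvectors of $S$ with eigenvalue greater than $4$. Write $n$ for the rank of $P$ and $T$ for the sum of these eigenvalues, so that $T\geq4n$ and $T=\int|Px|^2\,d\mu_A$. By \eqref{eq:normalized} with $b=0$,
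\begin{equation*}
\int e^{|Px|^2/4}\,d\mu(x)
=
\iint e^{Pg\cdot x/\sqrt2}\,d\mu(x)\,d\gamma(g)
\leq
\int e^{|Pg|^2/4}\,d\gamma(g)
=
2^{n/2}.
\end{equation*}
Jensen's inequality for $\mu_A$ now gives
\begin{equation*}
\frac T4\leq\log\frac{2^{n/2}}{\mu(A)}\leq\frac n2+\sqrt d\leq\frac T8+\sqrt d.
\end{equation*}
Thus $T\leq8\sqrt d$, and
\begin{equation*}
\iint(x\cdot y)^2\,d\mu_A(x)\,d\mu_A(y)=\tr S^2\leq16d+T^2\leq80d.
\end{equation*}
Since $80/13^2<1/2$, Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The two-point estimate}

For Frostman measures, the decay rate $|\lambda|^{d/2-s}$ in the next lemma is a standard consequence of Plancherel's theorem. What matters here is the constant. The factorization in the proof is a form of Mehler's formula.

\begin{lemma}[Two-point estimate with constant one]\label{lem:two-point}
Let $\mu$ be $s$-normalized. For all $\lambda\in\R$ and $f,g\in L^2(\mu)$,
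\begin{equation*}
\Big|\iint e^{\ii\lambda x\cdot y}f(x)g(y)\,d\mu(x)\,d\mu(y)\Big|
\leq
(1+\lambda^2)^{-(s-d/2)/2}\|f\|_{L^2(\mu)}\|g\|_{L^2(\mu)}.
\end{equation*}
\end{lemma}

\begin{proof}
By complex conjugation, we may assume that $\lambda\geq0$. Put $\omega=\sqrt{1+\lambda^2}$ and
\begin{equation*}
K(x,y)=\exp\Big(\lambda\omega\,x\cdot y-\frac{\lambda^2}{2}\big(|x|^2+|y|^2\big)\Big).
\end{equation*}
Taking $a=\lambda\omega x$ and $b=\lambda^2$ in \eqref{eq:normalized}, we find that $\int K(x,y)\,d\mu(y)\leq\omega^{-s}$ for every $x$. The kernel is positive and symmetric, so Schur's test gives
\begin{equation}\label{eq:schur}
\iint K(x,y)|f(x)||f(y)|\,d\mu(x)\,d\mu(y)\leq\omega^{-s}\|f\|_{L^2(\mu)}^2.
\end{equation}

Define
\begin{equation*}
\alpha=\frac{\omega+\lambda}{2\omega},
\qquad
\beta=\frac{\omega-\lambda}{2\omega},
\qquad
u=\sqrt{\lambda(\omega+\lambda)},
\qquad
v=\sqrt{\lambda(\omega-\lambda)}.
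\end{equation*}
These numbers satisfy
\begin{equation*}
\alpha+\beta=1,
\qquad
4\alpha\beta=\omega^{-2},
\qquad
uv=\lambda,
\qquad
\frac{u^2}{2\alpha}=\frac{v^2}{2\beta}=\lambda\omega.
\end{equation*}
For $p\in\R^d$, set
\begin{align*}
\phi_x(p)&=\exp\Big(-\frac\alpha2|p|^2+u\,p\cdot x-\frac{u^2}{2}|x|^2\Big),\\
\psi_y(p)&=\exp\Big(-\frac\beta2|p|^2+\ii v\,p\cdot y+\frac{v^2}{2}|y|^2\Big).
\end{align*}
We use the formula $\int e^{-c|p|^2/2+\zeta\cdot p}\,dp=(2\pi/c)^{d/2}e^{\zeta\cdot\zeta/(2c)}$, valid for $c>0$ and $\zeta\in\mathbb C^d$. With $c=1$, $c=2\alpha$ and $c=2\beta$, respectively, it gives
\begin{align}
\int\phi_x(p)\psi_y(p)\,dp&=(2\pi)^{d/2}e^{\ii\lambda x\cdot y},\label{eq:factor-one}\\
\int\phi_x(p)\overline{\phi_y(p)}\,dp&=(\pi/\alpha)^{d/2}K(x,y),\label{eq:factor-two}\\
\int\psi_x(p)\overline{\psi_y(p)}\,dp&=(\pi/\beta)^{d/2}K(x,y).\label{eq:factor-three}
\end{align}
In the last two identities we used $\lambda\omega-u^2=v^2-\lambda\omega=-\lambda^2$.

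Let $\Phi=\int f(x)\phi_x\,d\mu(x)$ and $\Psi=\int g(y)\psi_y\,d\mu(y)$. By \eqref{eq:schur}, \eqref{eq:factor-two} and \eqref{eq:factor-three},
\begin{equation*}
\|\Phi\|_{L^2(\R^d)}^2\leq(\pi/\alpha)^{d/2}\omega^{-s}\|f\|_{L^2(\mu)}^2,
\qquad
\|\Psi\|_{L^2(\R^d)}^2\leq(\pi/\beta)^{d/2}\omega^{-s}\|g\|_{L^2(\mu)}^2.
\end{equation*}
By \eqref{eq:factor-one}, the integral in the lemma equals $(2\pi)^{-d/2}\int\Phi\Psi\,dp$. Fubini's theorem applies throughout because $\mu$ has compact support. The Cauchy--Schwarz inequality now gives the desired estimate, with constant
\begin{equation*}
(2\pi)^{-d/2}\Big(\frac{\pi^2}{\alpha\beta}\Big)^{d/4}\omega^{-s}
=
(4\alpha\beta)^{-d/4}\omega^{-s}
=
\omega^{d/2-s}.
\qedhere
\end{equation*}
\end{proof}

\section{Edge-length measures and parameter derivatives}\label{sec:gap}

Define $D:(\R^d)^{m+1}\to\R^N$ by
\begin{equation*}
D(x_0,\ldots,x_m)=\Big(\frac{|x_i-x_j|^2}{2}\Big)_{0\leq i<j\leq m}.
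\end{equation*}
The \textit{edge-length measure} of an $s$-normalized measure $\mu$ is
\begin{equation*}
\nu=D_\#\big(\mu^{\otimes(m+1)}\big).
\end{equation*}
Since $D$ is continuous and $\supp\mu$ is compact,
\begin{equation}\label{eq:support}
\supp\nu\subset D\big((\supp\mu)^{m+1}\big).
\end{equation}
For $t\in\R^N$ and $r>0$, write $Q(t,r)=t+[-r,r]^N$. We also write $\one=(1,\ldots,1)\in\R^N$.

\begin{proposition}[Gap principle]\label{prop:gap}
Let $\mu$ be $s$-normalized, put $\kappa=s-d/2$, and suppose that $t\notin\supp\nu$.
\begin{enumerate}
\item If $n\geq1$ is an integer and $\kappa\geq n+N+1$, then for every $r>0$,
\begin{equation*}
\nu(Q(t,r))\leq(2r)^N\Big(\frac{eNr}{n}\Big)^n.
\end{equation*}
\item If $r\geq1$ and $\kappa\geq11Nr$, then
\begin{equation*}
\nu(Q(t,r))\leq e^{-6Nr}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
For $\Lambda=(\lambda_{ij})\in\R^N$,
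\begin{equation*}
\widehat\nu(\Lambda)
=
\int\exp\Big(-\frac\ii2\sum_{i<j}\lambda_{ij}|x_i-x_j|^2\Big)\,d\mu(x_0)\cdots d\mu(x_m).
\end{equation*}
Choose $i<j$ with $|\lambda_{ij}|=\|\Lambda\|_\infty$, and pin all vertices other than $x_i$ and $x_j$. The integrand then has the form $f(x_i)g(x_j)e^{\ii\lambda_{ij}x_i\cdot x_j}$ with $|f|=|g|=1$. Applying Lemma~\ref{lem:two-point} and integrating over the pins, we obtain
\begin{equation}\label{eq:fourier-decay}
|\widehat\nu(\Lambda)|\leq\big(1+\|\Lambda\|_\infty^2\big)^{-\kappa/2}.
\end{equation}

Assume that $\kappa\geq n+N+1$. Integration over the level sets of $\|\Lambda\|_\infty$ gives
\begin{align*}
\frac1{(2\pi)^N}\int\|\Lambda\|_\infty^n|\widehat\nu(\Lambda)|\,d\Lambda
&\leq
\frac N{\pi^N}\int_0^\infty\frac{\rho^{n+N-1}}{(1+\rho^2)^{\kappa/2}}\,d\rho\\
&\leq
\frac N{\pi^N}\int_0^\infty\frac{d\rho}{1+\rho^2}
\leq1.
\end{align*}
By Fourier inversion, $\nu$ has a density $h\in C^n(\R^N)$. If $\|w\|_\infty\leq r$, then $|\Lambda\cdot w|\leq Nr\|\Lambda\|_\infty$, and therefore
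\begin{equation}\label{eq:parameter-derivative}
\Big|\frac{d^n}{d\tau^n}h(t+\tau w)\Big|\leq(Nr)^n
\qquad\text{for all }\tau\in\R.
\end{equation}

Since $t\notin\supp\nu$, the function $h$ vanishes in a neighborhood of $t$. All of its derivatives vanish at $t$, however small that neighborhood may be. Taylor's theorem and \eqref{eq:parameter-derivative} give
\begin{equation*}
h(t+w)\leq\frac{(Nr)^n}{n!}\leq\Big(\frac{eNr}{n}\Big)^n.
\end{equation*}
Integrating over $\|w\|_\infty\leq r$ proves the first assertion.

For the second, take $n=\lceil e^2Nr\rceil$. Then $n+N+1\leq(e^2+3)Nr\leq11Nr$, so the first assertion applies. Since $2r\leq e^r$ and $n\geq7Nr$, it gives
\begin{equation*}
\nu(Q(t,r))\leq e^{Nr}e^{-n}\leq e^{-6Nr}.
\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nearly-regular}]
Set $r=\eps d+2\sqrt{Nd}$ and $s=d/2+11Nr$. Then $r\geq1$ and $s<\dimH(E)\leq d$. By Lemma~\ref{lem:normalization}, we may assume that $E$ contains the support of an $s$-normalized measure $\mu$. Define $t\in\R^N$ by $t_{ij}=s|v_i-v_j|^2$, so that $|t_{ij}-s|\leq\eps d$.

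By Lemma~\ref{lem:moments} and Chebyshev's inequality, each coordinate of $D$ differs from $s$ by more than $2\sqrt{Nd}$ with probability at most $2s/(4Nd)\leq1/(2N)$. Hence
\begin{equation*}
\nu(Q(t,r))\geq\frac12>e^{-6Nr}.
\end{equation*}
Proposition~\ref{prop:gap}(2) shows that $t\in\supp\nu$. By \eqref{eq:support}, there are $x_0,\ldots,x_m\in E$ with $|x_i-x_j|=\sqrt{2s}\,|v_i-v_j|$ for all $i,j$.
\end{proof}

\section{The Ramsey estimate and regular simplices}\label{sec:regular}

The preceding proof used a box that carries half of the mass of $\nu$. The gap principle requires far less. We now find a smaller box, centered on the diagonal, whose mass is still large enough.

\begin{proposition}[Almost regular simplices]\label{prop:ramsey}
Let $\mu$ be $s$-normalized. Let $q\geq2$ be an integer such that
\begin{equation}\label{eq:ramsey-condition}
(4q)^{mq+1}\leq e^{\sqrt d},
\end{equation}
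and set $r=39\sqrt d/q$. Then there is a real number $t_0\geq s-39\sqrt d$ such that
\begin{equation*}
\nu(Q(t_0\one,r))\geq(4q)^{-12Nq}.
\end{equation*}
\end{proposition}

\begin{proof}
Partition $J=[-13\sqrt d,13\sqrt d]$ into intervals $J_1,\ldots,J_q$ of length $2r/3$, with midpoints $c_1,\ldots,c_q$. By Lemma~\ref{lem:moments}, the quantity $(|x|^2-s)/2$ lies in $J$ with $\mu$-probability at least $1/2$. We may therefore fix $l_0$ such that
\begin{equation*}
A_0=\big\{x:(|x|^2-s)/2\in J_{l_0}\big\}
\end{equation*}
satisfies $\mu(A_0)\geq(4q)^{-1}$.

Put $L=mq+1$. Following the usual proof of Ramsey's theorem, we construct random points $x_1,\ldots,x_L$, colors $l_1,\ldots,l_L\in\{1,\ldots,q\}$, and sets $A_0\supset A_1\supset\cdots\supset A_L$ with $\mu(A_n)\geq(4q)^{-n-1}$.

Suppose that $1\leq n\leq L$ and that $A=A_{n-1}$ has been constructed. By \eqref{eq:ramsey-condition}, we have $\mu(A)\geq e^{-\sqrt d}$. Lemma~\ref{lem:hereditary} implies that
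\begin{equation*}
A^*=\big\{x\in A:\mu_A(\{y:x\cdot y\in J\})\geq1/4\big\}
\end{equation*}
satisfies $\mu(A^*)\geq\mu(A)/4$. Choose $x_n$ at random with law $\mu_{A^*}$. Let $l_n$ be the least index for which
\begin{equation*}
A_n=\{y\in A:x_n\cdot y\in J_{l_n}\}
\end{equation*}
has measure at least $\mu(A)/(4q)$. Such an index exists because $x_n\in A^*$. By Fubini's theorem, all of these objects depend measurably on the points already chosen.

Given $x_1,\ldots,x_{n-1}$, the conditional law of $x_n$ is at most $M\mu$, where $M=4(4q)^L$. Fix indices $n_0<\cdots<n_m$. Conditioning successively, starting from the last index, shows that
\begin{equation}\label{eq:domination}
\mathbb P\big((x_{n_0},\ldots,x_{n_m})\in U\big)\leq M^{m+1}\mu^{\otimes(m+1)}(U)
\end{equation}
for every Borel set $U\subset(\R^d)^{m+1}$.

Some color always occurs at least $m+1$ times among $l_1,\ldots,l_L$. Hence there are a fixed color $l$ and fixed indices $1\leq n_0<\cdots<n_m\leq L$ such that
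\begin{equation*}
\mathbb P(l_{n_0}=\cdots=l_{n_m}=l)\geq\frac1{qL^{m+1}}.
\end{equation*}
On this event, $x_{n_j}\in A_{n_i}$ for $i<j$, and so $x_{n_i}\cdot x_{n_j}\in J_l$. All of the points also lie in $A_0$. Set
\begin{equation*}
t_0=s+2c_{l_0}-c_l\geq s-39\sqrt d.
\end{equation*}
Each of the three terms on the right of \eqref{eq:distance-decomposition} is now determined up to an error of $r/3$. Thus $D(x_{n_0},\ldots,x_{n_m})\in Q(t_0\one,r)$ on the same event, and \eqref{eq:domination} gives
\begin{equation*}
\nu(Q(t_0\one,r))\geq\frac1{q(LM)^{m+1}}.
\end{equation*}
Both $q$ and $4L$ are at most $(4q)^L$, and $L\leq2mq$. Consequently,
\begin{equation*}
q(LM)^{m+1}\leq(4q)^{3L(m+1)}\leq(4q)^{12Nq}.
\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
We may assume that $d$ exceeds a large absolute constant, since increasing $C$ makes \eqref{eq:main-threshold} impossible for the remaining values of $d$. Set
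\begin{equation*}
W=d^{1/4}\sqrt{\log d},
\qquad
q=\Big\lfloor\frac{d^{1/4}}{\sqrt{\log d}}\Big\rfloor,
\qquad
r=\frac{39\sqrt d}{q}.
\end{equation*}
Then $q\geq2$, $q\log(4q)\leq W$ and $39W\leq r\leq78W$. Since $m\leq d^{1/5}$,
\begin{equation*}
(mq+1)\log(4q)\leq2d^{9/20}\sqrt{\log d}\leq\sqrt d,
\end{equation*}
so \eqref{eq:ramsey-condition} holds.

Let $s=d/2+22Nr$. Since $N\leq m^2$, hypothesis \eqref{eq:main-threshold} gives $s<\dimH(E)$ provided that $C\geq22\cdot78$. By Lemma~\ref{lem:normalization}, we may assume that $E$ contains the support of an $s$-normalized measure $\mu$. Let $t_0$ be given by Proposition~\ref{prop:ramsey}. Note that $t_0-r\geq d/2-78\sqrt d>0$.

For every $\tau\in[t_0-r,t_0+r]$, the box $Q(\tau\one,2r)$ contains $Q(t_0\one,r)$. Therefore
\begin{equation*}
\nu(Q(\tau\one,2r))\geq(4q)^{-12Nq}\geq e^{-12NW}>e^{-12Nr}.
\end{equation*}
Proposition~\ref{prop:gap}(2), applied with radius $2r$, shows that $\tau\one\in\supp\nu$. By \eqref{eq:support}, the set $E$ contains the vertices of a regular $m$-simplex of side $\sqrt{2\tau}$. As $\tau$ ranges over an interval, both assertions follow.
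\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The upper bound is Theorem~\ref{thm:regular} for $d\geq m^5$, and it follows from $s_d(\Delta_m)\leq d$ otherwise. A regular $m$-simplex contains an equilateral triangle, so the lower bound follows from \eqref{eq:mathe}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pins}]
For each integer $n\geq1$, the points that belong to a copy of $\Delta_m$ in $E$ with side at least $1/n$ form a compact set. The exceptional set is the complement in $E$ of the union of these sets, so it is Borel. It contains no similar copy of $\Delta_m$, and Theorem~\ref{thm:regular} bounds its dimension.
\end{proof}

\section{Simplices of arbitrary shape}\label{sec:general}

Let $V$ be a nondegenerate $m$-simplex. After a similarity, $V$ lies on the sphere of radius $1/2$ about the origin in $\R^m$. The vectors
\begin{equation*}
w_i=\big(v_i,\sqrt3/2\big)\in\R^{m+1}
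\end{equation*}
are linearly independent unit vectors. Let $G$ be their Gram matrix, so that $0<\det G\leq1$. Define $B_V\geq1$ and $t^V\in\R^N$ by
\begin{equation*}
B_V=360^{m+1}(\det G)^{-1/2},
\qquad
t^V_{ij}=\frac d2|v_i-v_j|^2\leq\frac d2.
\end{equation*}

We use two standard facts. The first is the volume bound
\begin{equation}\label{eq:volume}
|B(0,\tau\sqrt d)|\leq(2\pi e)^{d/2}\tau^d,
\end{equation}
which holds because the density of $\gamma$ is at least $(2\pi e)^{-d/2}$ on $B(0,\sqrt d)$. The second is Gaussian concentration in the following form \cite{Maurey}: for every nonempty Borel set $A\subset\R^d$ and every $R>0$,
\begin{equation}\label{eq:concentration}
\gamma(A)\,\gamma\big(\{g:\dist(g,A)\geq R\}\big)\leq e^{-R^2/4}.
\end{equation}

The important feature of the next estimate is that $B_V$ does not depend on the accuracy $\delta$.

\begin{proposition}[Approximate copies of a simplex]\label{prop:approximate}
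Let $0<\delta\leq1$, and set
\begin{equation*}
c(\delta)=\frac{\delta^2}{8\log(4/\delta)},
\qquad
s=(1-c(\delta))d.
\end{equation*}
If $d$ is sufficiently large in terms of $m$ and $\delta$, then the edge-length measure of every $s$-normalized measure $\mu$ satisfies
\begin{equation*}
\nu\big(Q(t^V,20\delta d)\big)\geq\frac12B_V^{-d}.
\end{equation*}
\end{proposition}

\begin{proof}
Put $R=\delta\sqrt d$ and
\begin{equation*}
A=\big\{g\in\R^d:\mu(B(g,R))\geq(\delta/40)^d\big\}.
\end{equation*}
We first bound $\gamma(A)$ from below. Let $\theta=\delta/4$ and $\rho=\sqrt{1-\theta^2}$. Let $x$ and $z$ be independent, with laws $\mu$ and $\gamma$, and set $X=\rho x+\theta z$. Apply \eqref{eq:normalized} with $a=\rho g/\theta^2$ and $b=\rho^2/\theta^2$. It shows that the density of $X$ at $g$ satisfies
\begin{equation*}
(2\pi\theta^2)^{-d/2}\int e^{-|g-\rho x|^2/(2\theta^2)}\,d\mu(x)
\leq
\theta^{s-d}(2\pi)^{-d/2}e^{-|g|^2/2}.
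\end{equation*}
Since $\theta^{s-d}=e^{\delta^2d/8}$, we obtain
\begin{equation}\label{eq:comparison}
\mathbb P(X\in A)\leq e^{\delta^2d/8}\gamma(A).
\end{equation}

By Lemma~\ref{lem:moments} and Markov's inequality, both $|x|$ and $|z|$ are at most $2\sqrt d$ with probability at least $1/2$. In that case $|X-x|\leq4\theta\sqrt d=R$, because $1-\rho\leq\theta$, and hence $|X|\leq3\sqrt d$. Given $x$, the density of $X$ is at most $(2\pi\theta^2)^{-d/2}$. By \eqref{eq:volume},
\begin{align*}
\mathbb P\big(|X-x|\leq R,\ |X|\leq3\sqrt d,\ X\notin A\big)
&\leq
(2\pi\theta^2)^{-d/2}\int_{B(0,3\sqrt d)\setminus A}\mu(B(g,R))\,dg\\
&\leq
\Big(\frac{3\sqrt e}{10}\Big)^d
\leq\frac14.
\end{align*}
Thus $\mathbb P(X\in A)\geq1/4$, and \eqref{eq:comparison} gives $\gamma(A)\geq\frac14e^{-\delta^2d/8}$.

Let $A'=\{g:\dist(g,A)<R\}$. By \eqref{eq:concentration} and the definition of $A$,
\begin{equation}\label{eq:enlarged}
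\gamma(A')\geq1-4e^{-\delta^2d/8},
\qquad
\mu(B(g,2R))\geq(\delta/40)^d
\quad\text{for }g\in A'.
\end{equation}
Let $\mathcal G$ be the set of tuples $(g_0,\ldots,g_m)\in(A')^{m+1}$ such that $D(g_0,\ldots,g_m)\in Q(t^V,\delta d)$.

To estimate $|\mathcal G|$, let $\Gamma$ be a $d\times(m+1)$ matrix with independent standard Gaussian entries, and take $g_i=\Gamma w_i$. Each $g_i$ has law $\gamma$. The variable $|g_i-g_j|^2/2$ has mean $t^V_{ij}$ and variance at most $d/2$. By \eqref{eq:enlarged}, Chebyshev's inequality and a union bound, this random tuple lies in $\mathcal G$ with probability at least $1/2$ when $d$ is large. Its density on $(\R^d)^{m+1}$ is at most $(\det G)^{-d/2}$. It follows that
\begin{equation}\label{eq:good-tuples}
|\mathcal G|\geq\frac12(\det G)^{d/2}.
\end{equation}

Suppose that $(g_0,\ldots,g_m)\in\mathcal G$ and that $x_i\in B(g_i,2R)$ for every $i$. Then $|g_i-g_j|\leq2\sqrt d$, and
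\begin{equation*}
\Big|\frac{|x_i-x_j|^2}{2}-\frac{|g_i-g_j|^2}{2}\Big|\leq8R\sqrt d+8R^2\leq16\delta d.
\end{equation*}
Hence $D(x_0,\ldots,x_m)\in Q(t^V,20\delta d)$. By \eqref{eq:enlarged} and Fubini's theorem,
\begin{align*}
|\mathcal G|\,(\delta/40)^{d(m+1)}
&\leq
\int_{\mathcal G}\prod_{i=0}^m\mu(B(g_i,2R))\,dg_0\cdots dg_m\\
&\leq
|B(0,2R)|^{m+1}\,\nu\big(Q(t^V,20\delta d)\big).
\end{align*}
Estimate \eqref{eq:volume} gives $|B(0,2R)|\leq(9\delta)^d$. The powers of $\delta$ cancel, and \eqref{eq:good-tuples} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose
\begin{equation*}
\delta=\frac{(2B_V)^{-6}}{400N},
\qquad
c_V=c(\delta)<\frac14,
\qquad
s=(1-c_V)d.
\end{equation*}
By Lemma~\ref{lem:normalization}, we may assume that $E$ contains the support of an $s$-normalized measure $\mu$. Suppose that $E$ contains no similar copy of $V$. Then $t^V\notin\supp\nu$ by \eqref{eq:support}.

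Let $n=\lceil d/6\rceil$. For large $d$, we have $s-d/2\geq d/4\geq n+N+1$. Proposition~\ref{prop:gap}(1), with $r=20\delta d$, gives
\begin{equation*}
\nu\big(Q(t^V,20\delta d)\big)
\leq
(40d)^N(120eN\delta)^n
\leq
(40d)^N(400N\delta)^{d/6}
=
(40d)^N(2B_V)^{-d}.
\end{equation*}
Once $d$ is large in terms of $V$, this contradicts Proposition~\ref{prop:approximate}.
\end{proof}

\section{Sets avoiding a configuration}\label{sec:examples}

We use the following case of M\'ath\'e's theorem \cite[Theorem~6.1]{Mathe}. Let $P$ be a nonzero polynomial of degree $k\geq1$ on $(\R^d)^n$ with rational coefficients, and let $\Phi_1,\ldots,\Phi_n$ be $C^1$ diffeomorphisms of $\R^d$. Then there is a compact set $E\subset\R^d$ of dimension $d/k$ that contains no distinct points $x_1,\ldots,x_n$ with
\begin{equation*}
P(\Phi_1(x_1),\ldots,\Phi_n(x_n))=0.
\end{equation*}
The choice $P=|x_1-x_2|^2-|x_1-x_3|^2$, with every $\Phi_i$ equal to the identity, gives \eqref{eq:mathe}.

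\begin{proof}[Proof of Proposition~\ref{prop:limits}]
If $V$ is affinely dependent, there are a nonempty set of indices $I$ and nonzero numbers $a_i$, $i\in I$, such that $\sum_{i\in I}a_i=0$ and $\sum_{i\in I}a_iv_i=0$. Every similar copy of $V$ satisfies the same relation. Apply M\'ath\'e's theorem with $\Phi_i(x)=a_ix$, taking $P$ to be the sum of the first coordinates of the points. The resulting set has dimension $d$ and contains no similar copy of $V$.

For the second assertion, let $n=\lfloor1/(3\eta)\rfloor$ and $M=3n$. By Behrend's theorem \cite{Behrend}, there is a set $A\subset\{0,\ldots,n-1\}$ with no nontrivial three-term arithmetic progression and with $\#A\geq ne^{-C\sqrt{\log n}}$. The self-similar set
\begin{equation*}
F=\Big\{\sum_{j\geq1}3a_jM^{-j}:a_j\in A\Big\}\subset[0,1]
\end{equation*}
has dimension $\log(\#A)/\log M\geq1-C'/\sqrt{\log(1/\eta)}$.

Suppose that $x,y,z\in F$ are not all equal, and let $j$ be the first position at which their digits $3a,3b,3c$ do not all agree. Then $a-2b+c$ is a nonzero integer. The later digits contribute at most $2M^{-j}$ to $|x-2y+z|$. Thus $|x-2y+z|\geq M^{-j}$, while $|x-z|\leq M^{1-j}$. Since $1/M\geq\eta$, we conclude that
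\begin{equation*}
|x-2y+z|\geq\eta|x-z|
\end{equation*}
for all $x,y,z\in F$. Squaring and summing over coordinates gives the same inequality for all $x,y,z$ in the product $F^d\subset\R^d$. Hence $F^d$ contains no similar copy of $V$. Finally, $\dimH(F^d)\geq d\dimH(F)$.
\end{proof}

\section{Future directions}\label{sec:future}

The error term in Theorem~\ref{thm:regular} comes entirely from the Ramsey step. The Fourier estimate \eqref{eq:fourier-decay} depends on $d$ only through the surplus $\kappa=s-d/2$. However, inner products are spread over a range of length about $\sqrt d$, and we must divide this range into about $\sqrt d/\kappa$ colors. We have no example showing that an error term is needed.

\begin{question}[The exact threshold]
Is $s_d(\Delta_2)=d/2$ for every $d\geq3$? Is the difference $s_d(\Delta_2)-d/2$ at least bounded?
\end{question}

The dependence on the shape also remains to be understood. Theorem~\ref{thm:nearly-regular} gives $\limsup_{d\to\infty}s_d(V)/d\leq1/2+11N\eps$ near the regular simplex, while Proposition~\ref{prop:limits} shows that this quantity can be arbitrarily close to $1$ for flat triangles. The proof of Theorem~\ref{thm:general} shows what would be enough to reach $1/2$ for a given shape: a lower bound $B^{-d}$ for the mass of approximate copies, with $B$ independent of the accuracy, for $s$-normalized measures with $s$ slightly larger than $d/2$.

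\begin{question}[Acute triangles]
Does $s_d(V)/d$ tend to $1/2$ for every acute triangle $V$?
\end{question}

\end{document}
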